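\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}
\title{On the Mean-Field Limit of Least-Action Solutions\\ of the Newtonian $N$-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A large system of gravitating bodies is expected to obey the Vlasov--Poisson equation. We derive this equation in three dimensions from Newton's equations for point masses, with no cutoff, noise or external field, for all solutions that minimize the action. The time interval is arbitrary, and no separation of the particles is assumed. Every smooth, compactly supported solution of the Vlasov--Poisson equation arises in this way for an explicit positive time, which is infinite for small data. The required initial data lie within mean distance $N^{-1/2}(\log N)^{3/2}$ of an independent sample. We also identify the leading correction to the trajectories. It has size $\sqrt{\log N/N}$ and is given by Chandrasekhar's velocity diffusion. The case of exactly independent initial data remains open.
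\end{abstract}

\section{Introduction}
A star in a galaxy is attracted by very many other stars, and only weakly by each of them. Its motion should therefore be governed by the smooth field of the total mass density. In formulas, one expects that as $N\to\infty$ the solutions of Newton's equations in $\R^3$,
\begin{equation}\label{newton}
\ddot x_i=\frac1N\sum_{j\neq i}\nabla w(x_i-x_j),\qquad w(x)=\frac1{|x|},
\end{equation}
are described by the \emph{Vlasov--Poisson equation}
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+\nabla U\cdot\nabla_vf=0,\qquad U=w*\rho,\qquad\rho=\int f\,\dd v.
\end{equation}

For Lipschitz forces such a limit was established by Braun and Hepp \cite{BH} and by Dobrushin \cite{Dob}. Fr\"ohlich, Knowles and Schwarz \cite{FKS} interpreted it as the converse of second quantization, and proved its quantum counterpart for the Coulomb potential. Their main tool is Kato's smoothing estimate, which bounds the time integral of $|x_i-x_j|^{-2}$ in every state. No such bound holds for general classical trajectories, and the classical Coulomb problem has remained unsolved.

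Milder singularities were treated by Hauray and Jabin \cite{HJ}, and locally square integrable forces by Bresch, Duerinckx and Jabin \cite{BDJ}. Recently Duerinckx and Jabin \cite{DJ} reached the Coulomb force in two dimensions. In three dimensions, and away from thermal equilibrium, the known results need one of the following:
\begin{itemize}
\item a cutoff, at distance $N^{-1/3+\varepsilon}$ in \cite{LP} and $N^{-5/12+\varepsilon}$ in \cite{FP};
\item noise, as in \cite{FW} and, for sub-Coulomb forces, in \cite{NN};
\item an a priori bound on the microscopic forces \cite{Kie};
\item a repulsive force and a single velocity at each point, as in the theorem of Duerinckx and Serfaty \cite{Ser}.
\end{itemize}
To our knowledge, it was not known whether a general smooth solution of \eqref{VP} is the limit of \emph{any} sequence of solutions of \eqref{newton}, even for a short time.

In this paper we prove the mean-field limit for the unmodified equations \eqref{newton}, in the class of solutions that minimize the action between their endpoints. Such a solution joins any two configurations in any given time. There are three main results.

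First, the theorem of Braun, Hepp and Dobrushin holds for minimizers: convergence at one time implies convergence at all interior times (Theorem \ref{thm:cauchy}). If only the endpoints converge, to an arbitrary measure with finite second moment, then the mass density converges and every limit point solves \eqref{VP} (Theorem \ref{thm:twopoint}). These statements are deterministic.

Second, every smooth, compactly supported solution $f$ of \eqref{VP} is such a limit, as long as its one-particle action is uniformly convex. We construct $f_0$-chaotic initial laws, with densities bounded by $C^N$, for which \eqref{newton} propagates chaos (Corollary \ref{cor:chaos}).

Third, we determine how the particles deviate from the characteristics $\gamma_i$ of \eqref{VP} (Theorem \ref{thm:fluct}). In law,
\[
x_i\approx\gamma_i+\sqrt{\frac{\log N}{N}}\;Y_i,\qquad\ddot Y_i=\nabla^2U(t,\gamma_i)Y_i+D^{1/2}\dot B_i,
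\]
where the $B_i$ are independent Brownian motions and $D$ is the diffusion matrix of Landau and Chandrasekhar \cite{Cha}. Thus the Coulomb logarithm of stellar dynamics is obtained from exact solutions of \eqref{newton}. For smooth potentials, where there is no logarithm, collisional corrections were derived in \cite{DSR}.

We do not prove the limit for initial data distributed exactly according to $f_0^{\otimes N}$. Our method also needs the force to be attractive.

The argument has five steps.
\begin{itemize}
\item[(1)] Average the action over displacements of one particle. This bounds the time-averaged density around that particle at all scales, uniformly in $N$, and replaces Kato's estimate.
\item[(2)] Show that solutions with this bound depend H\"older continuously on their data.
\item[(3)] Pass to the limit in the action, which becomes a convex functional of a measure on paths.
\item[(4)] Use a kinetic smoothing estimate and random matrix bounds to linearize the interaction around independent characteristics, uniformly in the displacements.
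\item[(5)] Apply the central limit theorem to the linearized problem.
\end{itemize}
The averaging in (1) is Marchal's device for excluding collisions \cite{Mar,Che}; the point here is that it gives an estimate independent of $N$. Step (2) adapts Dobrushin's coupling to a logarithmic modulus of continuity, as in \cite{Loe2}; time averages of the force were used in \cite{HJ}. Least action for measures on paths is due to Brenier \cite{Bre}. For continuous gravitating matter its convexity was exploited in \cite{BFH,Loe}, following Peebles' use of least action for galaxy orbits \cite{Pee}. Step (4) is phrased in terms of the modulated energy of \cite{Ser}.

Section \ref{sec:setup} fixes notation. Steps (1), (2) and (3) are carried out in Sections \ref{sec:close}, \ref{sec:stab} and \ref{sec:mf}. Section \ref{sec:exp} contains steps (4) and (5), which are combined in Section \ref{sec:fluct}. Section \ref{sec:gen} records some extensions.

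\section{Gravitating gases: the setup}\label{sec:setup}
Fix $T>0$ and write $x_{ij}=x_i-x_j$. The action of $x\in H^1([0,T];\R^{3N})$ is
\[
S_N(x)=\int_0^T\Bigl(\frac12\sum_i|\dot x_i|^2+\frac1N\sum_{i<j}w(x_{ij})\Bigr)\dd t\in[0,\infty].
\]
A \emph{minimizer} is a path of least action among those with the same endpoints. We associate with it the empirical measures
\[
P^N=\frac1N\sum_i\delta_{x_i(\cdot)},\qquad f^N_t=\frac1N\sum_i\delta_{(x_i(t),\dot x_i(t))},\qquad\rho_t^N=\frac1N\sum_i\delta_{x_i(t)}.
\]
For a general probability measure $P$ on paths $\gamma$, the laws of $(\gamma(t),\dot\gamma(t))$ and of $\gamma(t)$ are called $f_t$ and $\rho_t$. The Wasserstein distances are denoted by $\cW_p$.

We decompose the potential into scales. Let
\[
\phi_b(x)=(4\pi b^2)^{-3/2}e^{-|x|^2/4b^2},\qquad g_b(x)=b^{-3}e^{-|x|^2/8b^2}.
\]
Then
\begin{equation}\label{heat}
w_r:=w*\phi_r=8\pi\int_r^\infty b^2\phi_b\,\frac{\dd b}b,\qquad0\le w_r\le\min(w,1/r).
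\end{equation}
Cram\'er's bound on Hermite functions gives, for every multi-index $\alpha$,
\begin{equation}\label{hermite}
|\psi_b^\alpha|\le g_b,\qquad\text{where }\psi_b^\alpha:=b^{|\alpha|}\partial^\alpha\phi_b/\sqrt{\alpha!}.
\end{equation}

Let $\chi\in H_0^1(0,T)$ be positive on $(0,T)$. Add $\chi(t)\xi_i$ to $x_i$, with independent standard Gaussian vectors $\xi_i$, and take the expectation of the action. This shows that the infimum over paths with the endpoints of $x$ satisfies
\begin{equation}\label{smear}
\inf S_N\le\int_0^T\Bigl(\frac12\sum_i|\dot x_i|^2+\frac1N\sum_{i<j}w_{\chi(t)}(x_{ij})+\frac{3N}2\dot\chi^2\Bigr)\dd t.
\end{equation}
The right side is finite for $\chi_0(t)=(t(T-t))^{2/3}$. By the direct method and Fatou's lemma, minimizers therefore exist for all endpoints.

By a \emph{smooth solution} of \eqref{VP} we mean the solution whose initial datum is a probability density $f_0\in C_c^\infty(\R^6)$. It exists for all times and stays smooth and compactly supported \cite{Pfa}. Its \emph{characteristics} solve $\ddot\gamma=\nabla U(t,\gamma)$, and a \emph{random characteristic} is one with initial law $f_0$.

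Let $H=H^1_0([0,T];\R^3)$, with norm $\|y\|^2=\int|\dot y|^2\dd t$. For $y\in H^N$ put $\|y\|^2=\sum_i\|y_i\|^2$. Some of our results assume that there is a $\theta<1$ with
\begin{equation}\label{convex}
\int_0^T\|\nabla^2U(t)\|_\infty|y(t)|^2\dd t\le\theta\|y\|^2\qquad\text{for all }y\in H.
\end{equation}
The one-particle action $\int(\frac12|\dot\gamma|^2+U(t,\gamma))\dd t$ is then uniformly convex on paths with given endpoints. By Poincar\'e's inequality, \eqref{convex} holds if $T^2\sup_t\|\nabla^2U(t)\|_\infty<\pi^2$. By Hardy's inequality, it holds for every $T$ if $\sup_{t>0}t^2\|\nabla^2U(t)\|_\infty<1/4$. This is the case for the small solutions of Bardos and Degond \cite{BD}, after the unit of length is chosen so that their mass is one.

\section{Exclusion of close encounters}\label{sec:close}
\begin{lemma}\label{lem:dilute}
Let $x$ be a minimizer and $0<\tau<T/2$. For every $i$ and every $r>0$,
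\begin{equation}\label{key}
\frac1N\sum_{j\ne i}\int_\tau^{T-\tau}\one_{\{|x_{ij}(t)|\le r\}}\,\dd t\le\frac{8r^3}\tau.
\end{equation}
Moreover, $x$ has no collisions in $(0,T)$ and solves \eqref{newton} there.
\end{lemma}
\begin{proof}
Let $\chi(t)=2r\min(1,t/\tau,(T-t)/\tau)$. Replace $x_i$ by $x_i+\chi\omega$, where $|\omega|=1$, and keep the other paths. The action does not decrease. By Newton's theorem, the average of $w(x_{ij}+\chi\omega)$ over the sphere is $\min(|x_{ij}|^{-1},\chi^{-1})$. The term of the kinetic energy that is linear in $\omega$ has average zero. Hence
\[
\frac1N\sum_{j\ne i}\int_0^T\Bigl(\frac1{|x_{ij}|}-\frac1\chi\Bigr)_+\dd t\le\frac12\int_0^T\dot\chi^2\dd t=\frac{4r^2}\tau.
\]
If $t\in[\tau,T-\tau]$ and $|x_{ij}(t)|\le r$, the integrand is at least $1/(2r)$. This proves \eqref{key}.

Paths in $H^1$ are H\"older continuous with exponent $1/2$. A collision in $(\tau,T-\tau)$ would therefore make the left side of \eqref{key} at least $cr^2$ for small $r$, which is impossible. In the absence of collisions, \eqref{newton} is the Euler--Lagrange equation.
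\end{proof}

\begin{remark}
An encounter at distance $r$ with relative speed of order one contributes about $r/N$ to the left side of \eqref{key}. So minimizers have no such encounters at distances much smaller than $N^{-1/2}$.
\end{remark}

\section{Stability of dilute solutions}\label{sec:stab}
We now introduce a class of solutions that contains both particle systems and continuous media. Let $K=\nabla w$, with $K(0):=0$, and let $I$ be a compact interval. A probability measure $P$ on $C^1(I;\R^3)$ is an \emph{$A$-dilute solution} if, for $P$-almost every $\gamma$, the velocity $\dot\gamma$ is absolutely continuous and
\begin{equation}\label{dilute}
\ddot\gamma=(K*\rho_t)(\gamma),\qquad\int_I\rho_t\bigl(\{x:0<|x-\gamma(t)|\le r\}\bigr)\dd t\le Ar^3\quad\text{for all }r>0.
\end{equation}
By Lemma \ref{lem:dilute}, the measure $P^N$ of a minimizer is $(8/\tau)$-dilute on $[\tau,T-\tau]$. The law of a random characteristic of a smooth solution is dilute with $A=\frac{4\pi}3|I|\sup\rho$.

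Let $K_r=\nabla w_r$ and $k_r(x)=\one_{\{x\ne0\}}\max(|x|,r)^{-3}$, where $r\le1/2$. From \eqref{heat} and \eqref{hermite} we get, away from the origin,
\begin{equation}\label{kernels}
|K-K_r|\le C\int_0^rg_b\,\dd b,\qquad|\nabla K_r|\le Ck_r,\qquad k_r\le C+C\int_r^1g_b\,\frac{\dd b}b.
\end{equation}
It follows that
\begin{equation}\label{lip}
|K_r(x)-K_r(x')|\le C\bigl(k_r(x)+k_r(x')\bigr)|x-x'|.
\end{equation}
Indeed, if $0<|x|\le|x'|$, join the two points by a curve of length at most $C|x-x'|$ outside the open ball of radius $|x|$. If $x=0$, use $|K_r(x')|\le C|x'|k_r(x')$.

Condition \eqref{dilute} gives $\int_I((\one_{\{x\ne0\}}g_b)*\rho_t)(\gamma)\dd t\le CA$ for all $b$. Therefore
\begin{equation}\label{split}
\int_I(|K-K_r|*\rho_t)(\gamma)\,\dd t\le CAr,\qquad\int_I(k_r*\rho_t)(\gamma)\,\dd t\le C(A+|I|)\log\frac1r.
\end{equation}
In particular, $\int_I|\ddot\gamma|\dd t$ is bounded uniformly in $\gamma$.

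\begin{lemma}\label{lem:stab}
There are $C,a>0$, depending only on $A$ and $|I|$, such that any two $A$-dilute solutions satisfy
\[
\cW_1(f_t,f_t')\le C\bigl(\cW_1(f_s,f'_s)+\cW_1(f_s,f'_s)^a\bigr),\qquad s,t\in I.
\]
\end{lemma}
\begin{proof}
We may assume that the right side is finite. Choose a coupling $(\gamma,\gamma')$ of the two solutions that is optimal at time $s$, and put $z=\gamma-\gamma'$. If $(\tilde\gamma,\tilde\gamma')$ is an independent copy, then $\ddot z$ is the average of $K(\gamma-\tilde\gamma)-K(\gamma'-\tilde\gamma')$ over this copy. Replace $K$ by $K_r$ and use \eqref{lip}. The terms with $|z|$ and $|\tilde z|$ have equal expectations by symmetry. By \eqref{split}, for every interval $J\subset I$,
\begin{equation}\label{acc}
\E\int_J|\ddot z|\,\dd t\le Br+L\,\E\sup_J|z|,\qquad L=B\log\frac1r,
\end{equation}
where $B\ge2$ depends only on $A$ and $|I|$.

Suppose that $|J|\le1/(2L)$ and $t_0\in J$. Since $\sup_J|z|\le|z(t_0)|+\sup_J|\dot z|/(2L)$, we obtain
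\[
L\,\E\sup_J|z|+\E\sup_J|\dot z|+Br\le4\bigl(L\,\E|z(t_0)|+\E|\dot z(t_0)|+Br\bigr).
\]
Iterate this over an interval of length $1/(12B)$. The total factor is at most $4^{1+L/6B}\le4r^{-1/4}$. Thus $\Delta=\E|z|+\E|\dot z|$ satisfies
\[
\Delta(t)\le4r^{-1/4}\bigl(L\Delta(t_0)+Br\bigr),\qquad|t-t_0|\le\frac1{12B}.
\]
Take $r=\min(\Delta(t_0),1/2)$, or let $r\to0$ if $\Delta(t_0)=0$. This gives $\Delta(t)\le C(\Delta(t_0)+\Delta(t_0)^{1/2})$. A bounded number of such steps covers $I$.
\end{proof}

\section{The mean-field limit}\label{sec:mf}
\subsection{The initial value problem}
\begin{theorem}\label{thm:cauchy}
Let $T>0$, $0<\tau<T/2$ and $I=[\tau,T-\tau]$. Let $f$ be a smooth solution of \eqref{VP}. There are $C,a>0$, depending only on $T$, $\tau$ and $\sup_{I\times\R^3}\rho$, such that for every $N$ and every minimizer of $S_N$,
\[
\sup_{t\in I}\cW_1(f^N_t,f_t)\le C\bigl(\cW_1(f^N_s,f_s)+\cW_1(f^N_s,f_s)^a\bigr),\qquad s\in I.
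\]
\end{theorem}
\begin{proof}
Both solutions are dilute on $I$, so Lemma \ref{lem:stab} applies.
\end{proof}

\subsection{The two-point problem}
For a probability measure $P$ on $C([0,T];\R^3)$ define
\[
S(P)=\frac12\int\!\!\int_0^T|\dot\gamma|^2\dd t\,\dd P(\gamma)+\frac12\int_0^T\!\!\int(w*\rho_t)\,\dd\rho_t\,\dd t.
\]
Let $\mathcal P_\pi$ be the set of those $P$ under which $(\gamma(0),\gamma(T))$ has law $\pi$.

\begin{theorem}\label{thm:twopoint}
Let $T>0$. For each $N$ take a minimizer of $S_N$, and suppose that $\frac1N\sum_i\delta_{(x_i(0),x_i(T))}$ converges in $\cW_2$ to a probability measure $\pi$.
\begin{itemize}
\item[(i)] $N^{-1}S_N(x)\to\min_{\mathcal P_\pi}S<\infty$. The sequence $P^N$ is tight, and its limit points minimize $S$ on $\mathcal P_\pi$. All minimizers of $S$ have the same $\rho_t$, and $\rho^N_t\to\rho_t$ weakly for every $t$.
\item[(ii)] If $P^N\to P$ along a subsequence, then $f_t^N\to f_t$ weakly along it for every $t\in(0,T)$. The limit solves \eqref{VP} in the sense of distributions, and $\rho\in L^2_{\rm loc}((0,T);L^2(\R^3))$.
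\item[(iii)] Suppose that $\pi$ is the law of the endpoints of a random characteristic of a smooth solution $f$ satisfying \eqref{convex}. Then the whole sequence $f^N_t$ converges to $f_t$, for every $t\in(0,T)$.
\end{itemize}
\end{theorem}
\begin{proof}
(i) Let $P\in\mathcal P_\pi$ have finite kinetic energy; straight lines give one such measure. Couple $\gamma\sim P$ with a uniform index $\iota\in\{1,\dots,N\}$ so that the endpoints of $\gamma$ and $x_\iota$ are optimally coupled. Add to $\gamma$ the affine function that moves its endpoints to those of $x_\iota$. The resulting path $\tilde\gamma$ converges to $\gamma$ in mean square in $H^1$. Let $\tilde\rho_t$ be the law of $\tilde\gamma(t)$.

Choose $N$ independent paths, the $i$-th with the law of $\tilde\gamma$ given $\iota=i$. Apply \eqref{smear} to them with $\chi=\varepsilon\chi_0$, and take expectations:
\[
\frac1NS_N(x)\le\frac12\E\int_0^T|\dot{\tilde\gamma}|^2\dd t+\frac12\int_0^T\!\!\int(w_{\varepsilon\chi_0(t)}*\tilde\rho_t)\,\dd\tilde\rho_t\,\dd t+C\varepsilon^2.
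\]
The kernel is continuous and bounded by $1/(\varepsilon\chi_0(t))$, which is integrable in time. By dominated convergence, $\limsup N^{-1}S_N(x)$ is finite and at most $S(P)+C\varepsilon^2$. Hence it is at most $\inf_{\mathcal P_\pi}S$.

The bound on the kinetic energy gives tightness. Let $P$ now be a limit point. The kinetic energy is lower semicontinuous, and
\[
\frac1{N^2}\sum_{i\ne j}w(x_{ij})\ge\int(w_r*\rho^N_t)\,\dd\rho_t^N-\frac1{Nr}.
\]
Letting $N\to\infty$ and then $r\to0$, we get $S(P)\le\liminf N^{-1}S_N(x)$ along the subsequence. So $P$ is a minimizer and the actions converge. The kinetic energy is linear in $P$ and the Coulomb energy is strictly convex in $\rho_t$. Hence $\rho_t$ is unique for almost all $t$, and for all $t$ by continuity.

(ii) By Skorokhod's theorem there are random paths $\gamma^N\sim P^N$ and $\gamma\sim P$ with $\gamma^N\to\gamma$ uniformly, almost surely. Let $I=[\tau,T-\tau]$. For closed balls and $r'>r$,
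\[
\rho_t(B(\gamma(t),r))\le\liminf\rho^N_t(B(\gamma^N(t),r')).
\]
Fatou's lemma and \eqref{key} give $\int_I\rho_t(B(\gamma(t),r))\dd t\le8r^3/\tau$. Averaging over $\gamma$ bounds $\int_I\|\phi_b*\rho_t\|_2^2\dd t$ uniformly in $b$, so $\rho\in L^2(I\times\R^3)$.

For fixed $r$, the functions $(K_r*\rho^N_t)(\gamma^N(t))$ converge boundedly to $(K_r*\rho_t)(\gamma(t))$. By the first bound in \eqref{split}, $\ddot\gamma^N\to(K*\rho_t)(\gamma)$ in $L^1(I)$. Thus $\gamma^N\to\gamma$ in $C^1(I)$, and $P$ is a dilute solution. In particular $K*\rho_t$ is integrable with respect to $f_t\,\dd t$ on $I$. The chain rule for $\varphi(\gamma,\dot\gamma)$, with $\varphi$ a test function, gives \eqref{VP}.

(iii) Let $\rho$ and $U$ belong to $f$. If $P'\in\mathcal P_\pi$ has finite action, then up to a constant
\[
S(P')=\int\!\!\int_0^T\Bigl(\frac12|\dot\gamma|^2+U(t,\gamma)\Bigr)\dd t\,\dd P'+\frac12\int_0^T\!\!\int w*(\rho'_t-\rho_t)\,\dd(\rho_t'-\rho_t)\,\dd t.
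\]
By \eqref{convex}, the law of the random characteristic is the unique minimizer of the first term. It also makes the nonnegative second term vanish. So it is the only limit point.
\end{proof}

\section{Expansion around independent characteristics}\label{sec:exp}
In this section and the next, $f$ is a smooth solution satisfying \eqref{convex}, and $\gamma,\gamma_1,\gamma_2,\dots$ are independent random characteristics. Constants $C$ depend only on $f$ and $T$. We put
\[
\sigma=\sqrt{\log N/N},\qquad\gamma_{ij}=\gamma_i-\gamma_j.
\]
We consider scales $b\in[N^{-1/2},1]$ and write $n=Nb^2$. This is the typical number of particles that pass within distance $b$ of a given one.

\subsection{Kinetic smoothing}
Let $s\neq t$ and $\tau=|t-s|$. We show in Appendix \ref{app:twotime} that $(\gamma(s),\gamma(t))$ has a smooth density $p_{st}$ with
\begin{equation}\label{twotime}
|\partial_x^\alpha\partial_{x'}^\beta p_{st}(x,x')|\le C\tau^{-3-|\alpha|-|\beta|}\one_{\{|x-x'|\le C\tau\}},\qquad|\alpha|,|\beta|\le1.
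\end{equation}
The second part of the next lemma is a dual form of velocity averaging \cite{GLPS}.

\begin{lemma}\label{lem:smooth}
For every deterministic curve $z$ and $p=1,2,3$,
\begin{equation}\label{moments}
\E\Bigl(\int_0^Tg_b(z-\gamma)\,\dd t\Bigr)^p\le Cb^{2-2p}.
\end{equation}
If $\Phi(t,x)=b\,\partial\Theta(t,x)$, where $\partial$ is a spatial partial derivative, then
\begin{equation}\label{kato}
\E\Bigl|\int_0^T\Phi(t,\gamma(t))\,\dd t\Bigr|^2\le Cb\int_0^T\bigl(\|\Phi(t)\|_2^2+\|\Theta(t)\|_2^2\bigr)\dd t.
\end{equation}
\end{lemma}
\begin{proof}
For $p=1$ use that $\rho$ is bounded. The product of the integrands at times $s$ and $t$ has expectation at most $C\min(b^{-3},\tau^{-3})$, which gives the case $p=2$. For $p=3$, order the three times and bound the middle factor by $b^{-3}$. The result is at most $Cb^{-3}\int\tau\min(b^{-3},\tau^{-3})\dd\tau\le Cb^{-4}$.

By \eqref{twotime} and Schur's test, $|\E\,\Phi(s,\gamma(s))\Phi(t,\gamma(t))|$ is at most $C\|\Phi(s)\|_2\|\Phi(t)\|_2$. After integration by parts in both variables, it is also at most $Cb^2\tau^{-2}\|\Theta(s)\|_2\|\Theta(t)\|_2$. Use the first bound for $\tau\le b$ and the second for $\tau>b$.
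\end{proof}

\subsection{Encounter matrices}
Let $\cK=H^1([0,T];\R)$. Multiplication is continuous on $\cK$, and the normalized cosines form an orthonormal basis $(e_m)_{m\ge1}$ with $\|e_m\|_\infty\le C/m$. For $u\in\cK^N$, let $|u|_2$ and $|u|_\infty$ be the $\ell^2$ and $\ell^\infty$ norms of the sequence $\|u_i\|_\cK$. Define
\begin{align*}
B_b^\alpha(u,v)&=\frac1N\sum_{i\ne j}\int_0^Tu_iv_j\,\psi_b^\alpha(\gamma_{ij})\,\dd t,\\
G^\alpha_{b,i}(t)&=\frac1N\sum_{j\ne i}\psi^\alpha_b(\gamma_{ij}(t))-(\psi_b^\alpha*\rho_t)(\gamma_i(t)).
\end{align*}
By \eqref{moments}, the variables $a_{ij}=N^{-1}\int g_b(\gamma_{ij})\dd t$ satisfy
\begin{equation}\label{aij}
\E(a_{ij}^p\mid\gamma_i)\le CN^{-1}n^{1-p},\qquad p=1,2,3.
\end{equation}
Given $\gamma_i$, the integral $\int e_mG^\alpha_{b,i}\dd t$ is a sum of independent centred variables, up to a term $O(1/Nm)$. By \eqref{rosenthal} its $L^3$ norm is at most $Cn^{-1/2}/m$. Minkowski's inequality gives
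\begin{equation}\label{rows}
\E\|G^\alpha_{b,i}\|_{\cK^*}^3\le Cn^{-3/2}.
\end{equation}

We also need a bound on clustering. With probability tending to one, at all times every cube of side $N^{-2/5}$ contains at most $C$ of the points $\gamma_1,\dots,\gamma_N$, and every cube of side $N^{-3/10}$ at most $CN^{1/10}$. This follows from binomial tail bounds and a union bound over a grid in space and time, because $\rho$ and the velocities are bounded. On this event, which we call $\Omega_N$,
\begin{equation}\label{cluster}
\sup_{t,x}\sum_jg_b(x-\gamma_j(t))\le C\nu b^{-3},\qquad\nu=\begin{cases}1,&b\le N^{-2/5},\\\sqrt n+nb,&b>N^{-2/5}.\end{cases}
\end{equation}

\begin{lemma}\label{lem:matrix}
Let $\alpha\ne0$. There are random variables $X,X'\geq0$ such that
\[
|B^\alpha_b(u,v)|\le\bigl(X|u|_2+b^{-1}X'|u|_\infty\bigr)|v|_2\qquad\text{for all }u,v\in\cK^N,
\]
and, uniformly in $\alpha$ and $b$,
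\begin{align*}
\E X\one_{\Omega_N}&\le C\bigl(n^{-1/4}+b^{1/2}+(\log N)^{-3/2}\bigr),\\
\E X'\one_{\Omega_N}&\le C\min\bigl(1,n^{-1/4}(\log N)^3\bigr).
\end{align*}
\end{lemma}
\begin{proof}
For a set $\mathcal I\subset\{1,\dots,N\}$ with complement $\mathcal J$, restrict the sum in $B_b^\alpha$ to $i\in\mathcal I$ and $j\in\mathcal J$. The full form is four times the average of the restricted forms over all $\mathcal I$. It is therefore enough to treat a fixed $\mathcal I$.

Write the restricted form as $\sum_{i\in\mathcal I}\langle u_i,r_iv\rangle_\cK$, with operators $r_i:\cK^{\mathcal J}\to\cK$. Condition on $(\gamma_j)_{j\in\mathcal J}$, assume that these curves satisfy \eqref{cluster}, and call the conditional expectation $\E'$. The rows $r_i$ are then independent.

We have $\langle e_m,r_iv\rangle_\cK=\int e_m(t)\Phi(t,\gamma_i(t))\dd t$, where
\[
\Phi(t,x)=\frac1N\sum_{j\in\mathcal J}v_j(t)\psi^\alpha_b(x-\gamma_j(t)).
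\]
Since $\alpha\ne0$, we can write $\Phi=b\,\partial\Theta$ with both $|\Phi|$ and $|\Theta|$ bounded by $N^{-1}\sum_j|v_j|g_b(x-\gamma_j)$. By Cauchy--Schwarz and \eqref{cluster}, their squared $L^2$ norms are at most $CN^{-2}\nu b^{-3}|v|_2^2$. So \eqref{kato} yields
\begin{equation}\label{cov}
\sum_i\E'\|r_iv\|_\cK^2\le C\frac\nu n|v|_2^2.
\end{equation}
The Hilbert--Schmidt norm $h_i$ of $r_i$ satisfies $h_i^2\le C\sum_ja_{ij}^2$. By \eqref{aij} and \eqref{rosenthal}, $\E h_i^3\le Cn^{-3/2}$. Call the row $i$ \emph{light} if $h_i\le(\log N)^{-2}$, and \emph{heavy} otherwise.

Let $X$ be the operator norm of the matrix formed by the light rows. Project each $v_j$ onto the span of $e_1,\dots,e_{N^4}$. Since $a_{ij}\le C\sqrt N$, this changes the matrix by $O(N^{-1/2})$ in Hilbert--Schmidt norm. Now apply \eqref{chernoff} to the projected operators $\one_{\{i\text{ light}\}}r_i^*r_i$. With \eqref{cov} we get
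\[
\E'X^2\le C\bigl(\nu/n+(\log N)^{-3}\bigr).
\]
This proves the first bound, because $\nu/n\le n^{-1/2}+b$.

For the heavy rows put $X'=b\sup_{|v|_2\le1}\sum_{i\text{ heavy}}\|r_iv\|_\cK$. By \eqref{contraction}, Cauchy--Schwarz and \eqref{cov},
\[
\E'X'\le Cb\Bigl(\frac\nu n\sum_i\E'\one_{\{i\text{ heavy}\}}\Bigr)^{1/2}+Cb\Bigl(\sum_i\E'h_i^2\one_{\{i\text{ heavy}\}}\Bigr)^{1/2}.
\]
Let $q=\min(1,n^{-1/2}(\log N)^2)$. The third moment bound gives $\P(i\text{ heavy})\le Cq^3$ and $\E h_i^2\one_{\{i\text{ heavy}\}}\le Cq/n$. Hence $\E X'\one_{\Omega_N}\le C(\nu q^3+q)^{1/2}$. Either $\nu=1$, or $\nu\le2n$ and $n\ge N^{1/5}$. In both cases the second bound follows.
\end{proof}

\subsection{Linearization of the interaction}
For an even kernel $V$, define the time-integrated modulated energy
\[
F_V(x)=\int_0^T\Bigl(\frac1N\sum_{i<j}V(x_{ij})-\sum_i(V*\rho_t)(x_i)+\frac N2\int(V*\rho_t)\,\dd\rho_t\Bigr)\dd t.
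\]
It is linear in $V$. Fix $\varepsilon,\ell\in(0,1]$ and let
\[
R=\varepsilon\sigma,\qquad W=w_R-w_\ell,\qquad G_i=\frac1N\sum_{j\ne i}\nabla W(\gamma_{ij})-(\nabla W*\rho_t)(\gamma_i).
\]
We take $N$ so large that $N^{-1/2}\le R<\ell$. With $\bar x=(\gamma_1,\dots,\gamma_N)$, the error of linearization is
\[
\mathcal R(y)=F_W(\bar x+y)-F_W(\bar x)-\sum_i\int_0^TG_i\cdot y_i\,\dd t,\qquad y\in H^N.
\]

\begin{lemma}\label{lem:lin}
For each $M\ge1$ there is a random variable $\Xi\ge0$, with $\limsup_N\E\,\Xi\one_{\Omega_N}\le C_M\sqrt\ell$, such that
\begin{align*}
\mathcal R(y)&\ge-\Xi(\|y\|^2+\log N)-CM^{-2}\|y\|^2&&\text{for all }y\in H^N,\\
\mathcal R(y)&\le\Xi(\|y\|^2+\log N)&&\text{if }\max_i\|y_i\|\le MR.
\end{align*}
\end{lemma}
\begin{proof}
We have $F_W=8\pi\int_R^\ell b^2F_{\phi_b}\,\dd b/b$. At the scale $b$, put $z_i=\|y_i\|/b$ and $s_i=\one_{\{z_i\le M\}}$. Delete the particles with $s_i=0$ from both sums in $F_{\phi_b}(\bar x+y)$, and call the result $F'$. Since $\phi_b\ge0$ and $\rho$ is bounded,
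\[
F_{\phi_b}(\bar x+y)\ge F'-C\sum_i(1-s_i).
\]
The last term contributes at most $CM^{-2}\|y\|^2$ to the integral over $b$. If $\max_i\|y_i\|\le MR$, nothing is deleted.

Put $u_i^0=s_i-1$, and $u_i^\alpha=s_i(y_i/b)^\alpha$ for $\alpha\ne0$. The Taylor series of $\phi_b$ gives
\begin{equation}\label{taylor}
F'=F_{\phi_b}(\bar x)+\sum_\alpha c_{\alpha0}\sum_i\int_0^Tu_i^\alpha G^\alpha_{b,i}\,\dd t+\frac12\sum_{\alpha,\beta}c_{\alpha\beta}B_b^{\alpha+\beta}(u^\alpha,u^\beta),
\end{equation}
where $c_{\alpha\beta}=(-1)^{|\beta|}\sqrt{(\alpha+\beta)!}/(\alpha!\beta!)$. Note that $\sum|c_{\alpha\beta}|\lambda^{|\alpha|+|\beta|}<\infty$ for every $\lambda$.

In the double sum, the term $\alpha=\beta=0$ is nonnegative, and it vanishes if nothing is deleted. For the other terms we use $\|u_i^\alpha\|_\cK\le(CM)^{|\alpha|+1}\min(1,z_i)$. Lemma \ref{lem:matrix} gives
\[
b^2|B_b^{\alpha+\beta}(u^\alpha,u^\beta)|\le(CM)^{|\alpha|+|\beta|+2}\bigl(X\|y\|^2+X'\|y\|\bigr).
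\]

In the single sum, subtracting the term linear in $y$ replaces $s_i$ by $s_i-1$ in the terms with $|\alpha|=1$. After this, every coefficient of $G^\alpha_{b,i}$ has norm at most $(CM)^{|\alpha|+1}z_i^{4/3}$ in $\cK$. By H\"older's inequality,
\[
b^2\sum_i\|G^\alpha_{b,i}\|_{\cK^*}z_i^{4/3}\le X''\|y\|^{4/3},\qquad X''=\Bigl(b^2\sum_i\|G^\alpha_{b,i}\|^3_{\cK^*}\Bigr)^{1/3}.
\]
By \eqref{rows}, $\E X''\le Cn^{-1/6}$.

Integrate the expectations of $X,X',X''$ on $\Omega_N$ against $\dd b/b$ over $[R,\ell]$. Since $NR^2\to\infty$, the results are at most $C\sqrt\ell+o(1)$, $C\log\log N$ and $C$. Finally,
\[
X\|y\|^2+X'\|y\|+X''\|y\|^{4/3}\le\Bigl(X+\frac{X'}{(\log N)^{1/2}}+\frac{X''}{(\log N)^{1/3}}\Bigr)(\|y\|^2+\log N).
\]
Summing over $\alpha,\beta$ and integrating over $b$ defines $\Xi$.
\end{proof}

\subsection{The Coulomb logarithm}
Define the diffusion matrix
\begin{equation}\label{landau}
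D(t,x,v)=2\pi\int\frac1{|v-v'|}\Bigl(\mathrm{Id}-\frac{(v-v')\otimes(v-v')}{|v-v'|^2}\Bigr)f_t(x,v')\,\dd v'.
\end{equation}
Let $B$ be a Brownian motion in $\R^3$ independent of $\gamma$. By \eqref{convex}, there are unique $\eta_i,Y\in H$ with
\begin{equation}\label{jacobi}
\ddot\eta_i=\nabla^2U(t,\gamma_i)\eta_i+G_i,\qquad\ddot Y=\nabla^2U(t,\gamma)Y+D(t,\gamma,\dot\gamma)^{1/2}\dot B.
\end{equation}

\begin{lemma}\label{lem:clt}
For every bounded deterministic $h:[0,T]\to\R^3$,
\begin{equation}\label{third}
\E\Bigl|\int_0^Th\cdot G_i\,\dd t\Bigr|^3\le C\sigma^3\|h\|_\infty^3,\qquad\E\|\eta_i\|^3\le C\sigma^3.
\end{equation}
For each $k$, the pairs $(\gamma_i,\eta_i/\sigma)$, $i\le k$, converge jointly in law in $C^1\times H$ to $k$ independent copies of $(\gamma,Y)$.
\end{lemma}
\begin{proof}
For a fixed characteristic $z$ put
\[
\xi_b=b^2\int_0^Th\cdot\nabla\phi_b(z-\gamma)\,\dd t,\qquad\xi=8\pi\int_R^\ell\xi_b\frac{\dd b}b=\int_0^Th\cdot\nabla W(z-\gamma)\,\dd t.
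\]
Define $\xi_b'$ and $\xi'$ in the same way from $z'$ and $h'$. We may assume $|h|,|h'|\le1$.

Let $b\le b'$ and $\tau=|t-s|$. Use \eqref{twotime}, integrating by parts in neither variable, in the first, or in both. This gives
\[
\bigl|\E\,\nabla\phi_b(z(s)-\gamma(s))\otimes\nabla\phi_{b'}(z'(t)-\gamma(t))\bigr|\le C\min\bigl(b^{-1}b'^{-4},\tau^{-1}b'^{-4},\tau^{-5}\bigr).
\]
Integration over $s$ and $t$ yields
\begin{equation}\label{decor}
|\E\,\xi_b\xi'_{b'}|\le C(b/b')^2\bigl(1+\log(b'/b)\bigr).
\end{equation}
Hence $\E\xi^2\le C\log N$. By \eqref{moments}, the $L^3$ norm of $\xi_b$ is at most $Cb^{-1/3}$, so $\E|\xi|^3\le C/R\le C\sqrt N$. Also $|\E\xi|\le C$. Now \eqref{rosenthal} gives the first bound in \eqref{third}. The space $H$ has an orthonormal basis whose $m$-th element is $O(1/m)$ in the supremum norm. Summing over it gives the second bound, and shows that $G_i/\sigma$ is tight in $H^*$.

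Next let $h,h'$ be continuous. Fix $\lambda>0$ and let $b\to0$ in $\E\,\xi_b\xi_{\lambda b}$. Substitute $t=s+b\vartheta$, $\gamma(s)=z(s)-b\zeta$ and $\dot\gamma(s)=\dot z(s)-u$. The bound preceding \eqref{decor} dominates the integrand in $\vartheta$ by $C_\lambda\min(1,|\vartheta|^{-5})$. The limit is
\[
\lambda^2\int_0^T\!\dd s\int\dd u\,f_s(z,\dot z-u)\int_\R\dd\vartheta\int\dd\zeta\;\bigl(h\cdot\nabla\phi_1(\zeta)\bigr)\bigl(h\cdot\nabla\phi_\lambda(\zeta+\vartheta u)\bigr).
\]
Let $h_\perp$ be the component of $h(s)$ orthogonal to $u$. By Plancherel's theorem, the two inner integrals equal
\[
\frac1{(2\pi)^2|u|}\int_{u^\perp}(h\cdot p)^2e^{-(1+\lambda^2)|p|^2}\dd p=\frac{|h_\perp|^2}{8\pi|u|(1+\lambda^2)^2}.
\]
We have $\int_0^\infty\lambda(1+\lambda^2)^{-2}\dd\lambda=1/2$ and $\log(\ell/R)\sim\frac12\log N$. With \eqref{decor} and dominated convergence it follows that
\[
\frac{\E\xi^2}{\log N}\to\int_0^Th\cdot D(s,z,\dot z)h\,\dd s.
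\]
Two distinct characteristics meet at most once, by \eqref{convex}. So for $z\ne z'$ the same substitution gives $\E\,\xi_b\xi'_{\lambda b}\to0$, and thus $\E\xi\xi'=o(\log N)$.

The terms $j\le k$ in $G_1,\dots,G_k$ have expected $L^1(0,T)$ norm $O(1/N)$ and can be dropped. Given $\gamma_1,\dots,\gamma_k$, the other terms are independent. Lyapunov's condition holds because $N\E|\xi|^3/(N\log N)^{3/2}\to0$. Hence the $G_i/\sigma$ converge conditionally to independent Gaussian noises with the covariance in \eqref{jacobi}. The map $G_i\mapsto\eta_i$ is continuous from $H^*$ to $H$, and the claim follows.
\end{proof}

\section{Fluctuations and propagation of chaos}\label{sec:fluct}
We can now describe the exact solutions to leading order in $N$.

\begin{theorem}\label{thm:fluct}
Let $f$ be a smooth solution of \eqref{VP} satisfying \eqref{convex}, and let $\gamma_1,\dots,\gamma_N$ be independent random characteristics. Let $x$ be any measurably chosen minimizer of $S_N$ with $x_i(0)=\gamma_i(0)$ and $x_i(T)=\gamma_i(T)$. Then
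\[
\frac1N\sum_{i=1}^N\delta_{(\gamma_i,\,\sqrt{N/\log N}\,(x_i-\gamma_i))}\longrightarrow\mathrm{Law}(\gamma,Y)
\]
in probability, for the distance $\cW_2$ on $C^1\times H$. Here $Y$ is given by \eqref{landau} and \eqref{jacobi}. In particular,
\[
\frac1{\log N}\sum_{i=1}^N\int_0^T|\dot x_i-\dot\gamma_i|^2\dd t\longrightarrow\E\|Y\|^2\in(0,\infty)\qquad\text{in probability.}
\]
\end{theorem}
\begin{remark}
In the usual notation, \eqref{landau} corresponds to a Coulomb logarithm equal to $\frac12\log N$. It comes from impact parameters between $N^{-1/2}$ and $1$, in agreement with Lemma \ref{lem:dilute}. For independent initial data one expects impact parameters down to $N^{-1}$, and hence twice this value.
\end{remark}
\begin{proof}
We use four parameters, to be chosen in this order: $\kappa$ large, $\varepsilon$ small, $M\ge\kappa/\varepsilon$ large, and $\ell$ small. For $h\in H$ let
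\[
q_i(h)=\int_0^T\Bigl(\frac12|\dot h|^2+U(t,\gamma_i+h)-U(t,\gamma_i)-\nabla U(t,\gamma_i)\cdot h\Bigr)\dd t.
\]
Since $\ddot\gamma_i=\nabla U(t,\gamma_i)$, there is a number $c$, independent of $y\in H^N$, such that
\[
S_N(\bar x+y)=c+\sum_iq_i(y_i)+F_w(\bar x+y)-F_W(\bar x).
\]
We compare this with $J(y)=\sum_i(q_i(y_i)+\int G_i\cdot y_i\,\dd t)$.

\emph{Lower bound.} Write $w=(w-w_R)+W+w_\ell$. The first kernel is nonnegative and has integral $4\pi R^2$. Hence $F_{w-w_R}\ge-CNR^2$. The last kernel is positive definite, so $F_{w_\ell}\ge-Tw_\ell(0)/2$. By Lemma \ref{lem:lin},
\begin{equation}\label{lower}
S_N(\bar x+y)\ge c+J(y)-\Xi(\|y\|^2+\log N)-CM^{-2}\|y\|^2-C\varepsilon^2\log N-C/\ell.
\end{equation}

\emph{Upper bound.} Let $\tilde\eta_i=\eta_i\min(1,\kappa\sigma/\|\eta_i\|)$ and $\tilde x=\bar x+\tilde\eta$. Apply \eqref{smear} to $\tilde x$, with
\[
\chi(t)=R\min\bigl(1,t/\tau,(T-t)/\tau\bigr)^{2/3},\qquad\tau=\varepsilon^{3/2}.
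\]
Then $N\int\dot\chi^2\le C\sqrt\varepsilon\log N$. Since $\|\tilde\eta_i\|\le MR$, Lemma \ref{lem:lin} gives
\begin{equation}\label{upper}
\min S_N\le c+J(\tilde\eta)+\Xi(\|\eta\|^2+\log N)+C\sqrt\varepsilon\log N+V_1+V_2,
\end{equation}
where
\[
V_1=\frac1N\sum_{i<j}\int_0^T(w_{\chi(t)}-w_R)(\tilde x_{ij})\,\dd t,\qquad V_2=F_{w_\ell}(\tilde x)+\frac T2w_\ell(0).
\]
Both terms are nonnegative. Because $R\le\kappa\sigma$ and $|\tilde x_{ij}-\gamma_{ij}|\le C\kappa\sigma$, the integrand of $V_1$ is at most $C\chi^{-1}(\kappa\sigma)^3g_{\kappa\sigma}(\gamma_{ij})$. It vanishes on $[\tau,T-\tau]$. Thus
\[
\E V_1\le CN(\kappa\sigma)^3\tau/R=C\kappa^3\sqrt\varepsilon\log N.
\]

Up to a constant factor, $V_2$ equals
\[
N\int_0^T\!\!\int\frac{e^{-\ell^2|p|^2}}{|p|^2}\Bigl|\frac1N\sum_je^{-\mathrm ip\cdot\tilde x_j(t)}-\hat\rho_t(p)\Bigr|^2\dd p\,\dd t.
\]
Expand the exponential to first order in $\tilde\eta_j$. The term of order zero, together with $\hat\rho_t$, has mean square at most $1/N$. The remainder is $O(|p|^2\kappa^2\sigma^2)$. The term of order one is $O(|p|\kappa\sigma)$, and we claim that its mean square is $o(\sigma^2)$. Indeed, by Lemma \ref{lem:clt} any two of its summands, divided by $\sigma$, are asymptotically independent. Their limits have mean zero since $(\gamma,Y)$ and $(\gamma,-Y)$ have the same law. By dominated convergence, $\E V_2=o(\log N)$.

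\emph{Conclusion.} By \eqref{convex}, the Hessian of $J$ on $H^N$ is at least $1-\theta$. By \eqref{jacobi}, the $i$-th component of its gradient at $\tilde\eta$ has norm at most $C(\|\eta_i-\tilde\eta_i\|+\kappa^2\sigma^2)$. Therefore
\[
J(y)-J(\tilde\eta)\ge\frac{1-\theta}4\|y-\tilde\eta\|^2-C\|\eta-\tilde\eta\|^2-CN\kappa^4\sigma^4.
\]
By \eqref{third}, $\E\|\eta\|^2\le C\log N$ and $\E\|\eta-\tilde\eta\|^2\le C\kappa^{-1}\log N$.

Take $y=x-\bar x$ and combine the last display with \eqref{lower} and \eqref{upper}. Whenever $M^{-2}+\Xi$ is below a fixed small constant, we obtain
\[
\|y-\eta\|^2\le C(M^{-2}+\Xi)(\|\eta\|^2+\log N)+V,
\]
where $V\ge0$ and $\limsup_N\E V/\log N\le C(\kappa^{-1}+\kappa^3\sqrt\varepsilon)$. Given $\beta>0$, Markov's inequality and Lemma \ref{lem:lin} allow us to choose the four parameters so that
\[
\limsup_N\P\bigl(\|y-\eta\|^2>\beta\log N\bigr)\le\beta.
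\]
By Lemma \ref{lem:clt} with $k=2$, the empirical measure of the pairs $(\gamma_i,\eta_i/\sigma)$ converges weakly in probability to the law of $(\gamma,Y)$. The third moments in \eqref{third} improve this to convergence in $\cW_2$. The limit does not depend on the parameters, and $\beta$ is arbitrary.
\end{proof}

We finally restate the result in terms of initial data. We write $Z_N=O_\P(r_N)$ if $Z_N/r_N$ is tight.

\begin{corollary}\label{cor:chaos}
Let $f$ be a smooth solution of \eqref{VP} satisfying \eqref{convex}. There are symmetric probability densities $F_N\le C^N$ on $\R^{6N}$ with the following properties. The solution of \eqref{newton} with initial law $F_N$ exists on $[0,T]$ without collisions, almost surely. It can be coupled with independent random characteristics so that, for every $t\in[0,T]$,
\[
\frac1N\sum_i\bigl(|x_i(t)-\gamma_i(t)|+|\dot x_i(t)-\dot\gamma_i(t)|\bigr)=O_\P\bigl(N^{-1/2}(\log N)^{3/2}\bigr).
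\]
In particular, for all $k$ and $t\in[0,T]$, its $k$-particle marginal converges weakly to $f_t^{\otimes k}$.
\end{corollary}
\begin{proof}
By continuity, \eqref{convex} holds on a larger interval $[-2\tau,T+2\tau]$, with a larger $\theta<1$. Let $x=\bar x+y$ be the minimizer of Theorem \ref{thm:fluct} on that interval. Relabel the particles at random, and let $F_N$ be the law of $(x(0),\dot x(0))$. The theorem gives $N^{-1}\sum_i\|y_i\|^2=O_\P(\sigma^2)$, which controls the positions.

For the velocities put $t'=T+\tau$ and $h(s)=\one_{[t,t']}(s)(t'-s)/(t'-t)$. Then
\[
\dot y_i(t)=\frac{y_i(t')-y_i(t)}{t'-t}-\int h\,\ddot y_i\,\dd s.
\]
In $\ddot y_i=(K*\rho^N_s)(x_i)-(K*\rho_s)(\gamma_i)$, replace $K$ by $K_\sigma$. By \eqref{split} this changes the integral by $O(\sigma)$.

Next replace $x_{ij}$ by $\gamma_{ij}$. By \eqref{lip}, \eqref{split} and symmetry, the error averaged over $i$ is at most
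\[
\frac CN\sum_i\|y_i\|(\log N+A_i),\qquad A_i=\frac1N\sum_{j\ne i}\int k_\sigma(\gamma_{ij})\,\dd s.
\]
By \eqref{kernels} and \eqref{aij}, $\E A_i^2\le C(\log N)^2$. So this error is $O_\P(\sigma\log N)$.

What remains is the fluctuating force for the kernel $w_\sigma=(w_\sigma-w_1)+w_1$. The first part contributes $O(\sigma)$ in expectation, by \eqref{third} with $\varepsilon=\ell=1$. The second has a bounded force and contributes $O(N^{-1/2})$. This proves the estimate. The convergence of marginals follows by symmetry, and the bound on $F_N$ is proved in Appendix \ref{app:twotime}.
\end{proof}

\section{Some generalizations}\label{sec:gen}
Theorem \ref{thm:cauchy} uses much less than minimality. The proof of Lemma \ref{lem:dilute} varies one particle at a time. Suppose that no variation of a single path, supported in a time interval of length $3\tau$, lowers the action. Covering $[\tau,T-\tau]$ by intervals of length $\tau$ gives \eqref{dilute} with $A=CT/\tau^2$, for $T\ge3\tau$. So the conclusion of Theorem \ref{thm:cauchy} holds for all such solutions of \eqref{newton}.

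The masses need not be equal either. For masses $m_i>0$ with sum one, divide the variation of the action by the mass of the particle being moved. This gives \eqref{key} with $m_j$ in place of $1/N$. Lemma \ref{lem:stab} and Theorem \ref{thm:cauchy} then apply to the weighted empirical measure, with the same constants.

\appendix
\section{Probabilistic inequalities}
For independent real random variables $Z_j$, Rosenthal's inequality \cite{Ros} gives
\begin{equation}\label{rosenthal}
\E\Bigl|\sum_j(Z_j-\E Z_j)\Bigr|^3+\E\Bigl(\sum_jZ_j^2\Bigr)^{3/2}\le C\Bigl(\sum_j\E Z_j^2\Bigr)^{3/2}+C\sum_j\E|Z_j|^3.
\end{equation}
For independent positive semidefinite $d\times d$ matrices with $\|A_i\|\le L$, the matrix Chernoff inequality \cite[Theorem 5.1.1]{Tro} states that
\begin{equation}\label{chernoff}
\E\Bigl\|\sum_iA_i\Bigr\|\le(e-1)\Bigl\|\sum_i\E A_i\Bigr\|+L\log d.
\end{equation}
For independent Hilbert--Schmidt operators $r_i$ between separable real Hilbert spaces,
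\begin{equation}\label{contraction}
\E\sup_{\|v\|\le1}\sum_i\|r_iv\|\le\sup_{\|v\|\le1}\sum_i\E\|r_iv\|+C\Bigl(\sum_i\E\|r_i\|_{\rm HS}^2\Bigr)^{1/2}.
\end{equation}
When the $r_i$ are linear functionals, this is the symmetrization inequality followed by the contraction principle \cite[Lemma 6.3 and Theorem 4.12]{LT}. In general, take independent standard cylindrical Gaussians $\zeta_i$, so that $\|r_iv\|=\sqrt{\pi/2}\,\E_\zeta|\langle r_i^*\zeta_i,v\rangle|$. Move $\E_\zeta$ outside the supremum and apply the first case to $r_i^*\zeta_i$.

\section{Two Jacobian estimates}\label{app:twotime}
\emph{Proof of \eqref{twotime}.} Let $t=s+\tau$ with $\tau>0$. By \eqref{convex}, exactly one characteristic joins $x$ at time $s$ to $x'$ at time $t$. In the rescaled time $\vartheta\in[0,1]$ it solves $\zeta''=\tau^2\nabla U(s+\tau\vartheta,\zeta)$. The linearized Dirichlet problem is coercive with constant $1-\theta$, uniformly in $s$ and $\tau$. By the implicit function theorem, $\zeta'(0)$ is smooth in $(x,x')$, and its derivatives of each positive order are uniformly bounded.

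The initial velocity is $v=\zeta'(0)/\tau$. The map $x'\mapsto v$ has a smooth inverse, given by the flow, so its Jacobian has constant sign. Now differentiate
\[
p_{st}(x,x')=f_s(x,v)\,|\det\partial_{x'}v|,
\]
and use that velocities are bounded on the support of $f$.

\medskip
\emph{Proof that $F_N\le C^N$.} By Liouville's theorem we may work at the left end of the interval of minimization, which we call $[0,T]$ again. Almost surely the minimizer has no collisions, including at its endpoints. Along such a minimizer, the matrix $Q(t)=\partial x(t)/\partial\dot x(0)$ solves $\ddot Q=\mathsf HQ$, where $\mathsf H$ is the Hessian of $N^{-1}\sum_{i<j}w(x_{ij})$. Since $w$ is harmonic, $\operatorname{tr}\mathsf H=0$.

By Jacobi's necessary condition, $Q$ is invertible on $(0,T)$. The matrix $Z=\dot QQ^{-1}$ is symmetric, and
\[
\operatorname{tr}\dot Z=-\operatorname{tr}Z^2\le-(\operatorname{tr}Z)^2/3N.
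\]
As in Bishop's volume comparison, $(\det Q)^{1/3N}$ is therefore concave, and $|\det Q(T)|\le T^{3N}$.

Let $E\subset\R^{6N}$ be a Borel set. By the area formula, the endpoints of the collision-free minimizers with initial data in $E$ fill a volume of at most $T^{3N}|E|$. The endpoints have density $p_{0T}^{\otimes N}$. Hence $F_N\le(T^3\|p_{0T}\|_\infty)^N$.

\end{document}
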